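# Toeplitz involutions: sums of squares beyond the Hurwitz–Radon bound, and an exponential entanglement advantage in zero-error capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We write $(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)$ as a sum of $O\big(n^2\,2^{-\frac12\sqrt{\log n}}\big)$ squares of bilinear forms with coefficients $0,\pm1$. Over the integers and the reals, the best previous bound was $O(n^2/\log n)$, from the work of Radon and Hurwitz in 1922–23. The same construction gives classical channels whose entanglement-assisted zero-error capacity, in bits, is exponential in their unassisted zero-error capacity. This settles a question of Leung, Mančinska, Matthews, Ozols and Roy. Both results use a symmetry over a finite field that resembles the code–channel symmetry of the Toeplitz space-time codes of Liu, Zhang and Wong.

All logarithms are to base 2.

## 1. Problems and results

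### 1.1 Sums of squares

A *formula of size* $[r,s,N]$ over a commutative ring $K$ is an identity

$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=f_1^2+\dots+f_N^2,$$

where the $f_j$ are bilinear forms in $x,y$ with coefficients in $K$. Let $\sigma_K(n)$ be the least $N$ for which a formula of size $[n,n,N]$ exists. Determining the possible sizes is Hurwitz's problem of 1898; see Shapiro's book [4].

The best previously known asymptotic results are as follows.

- Radon [2] and Hurwitz [3] constructed formulas of size $[2j,2^j,2^j]$, which can be taken over $\mathbb Z$. Cutting the variables into blocks gives $\sigma_{\mathbb R}(n)\le\sigma_{\mathbb Z}(n)=O(n^2/\log n)$. Many further real and integer formulas have been found [4, 6]. To my knowledge, none improves this order of growth.
- Hrubeš [9] proved the bound $O(n^{1.62})$ over $\mathbb C$ and over fields of positive characteristic. His theorem does not cover $\mathbb R$ or $\mathbb Z$. Zhang and Zhu [10] showed that a complex formula need not have a real counterpart of the same size.
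- Hrubeš, Wigderson and Yehudayoff proved $\sigma_{\mathbb Z}(n)=\Omega(n^{6/5})$ [8] and connected the problem to non-commutative circuits [7]. Raz [11] reports very recent lower bounds by Liu and by Sra for the problem of [7].

We show that the Hurwitz–Radon order is not optimal over $\mathbb R$, or even over $\mathbb Z$. It can be beaten by more than any power of $\log n$.

**Theorem 1.** *For $\ell\ge1$ put $n_\ell=2^{4\ell^2+\ell}$. There is an explicit formula of size $[n_\ell,n_\ell,N]$ with coefficients in $\{0,1,-1\}$ and $N<2^{1-\ell}n_\ell^2$. Consequently, for every $n\ge1$,*

$$\sigma_{\mathbb R}(n)\le\sigma_{\mathbb Z}(n)\le 18\,n^2\,2^{-\frac12\sqrt{\log n}}.$$

### 1.2 Zero-error capacity

The *confusability graph* $G$ of a classical channel has the inputs as vertices. Two inputs are adjacent if they can produce the same output. Let $C_0(G)$ be the zero-error capacity in bits per channel use. Let $C_0^E(G)$ be the zero-error capacity when sender and receiver may share a finite-dimensional entangled state.

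Cubitt, Leung, Matthews and Winter [12] showed that entanglement can help in a single use of a channel. Leung, Mančinska, Matthews, Ozols and Roy [13] showed that it can increase the capacity. Their better example has $C_0\le\log9$ and $C_0^E=\log15$. In their conclusion they asked "whether $C_0^E(G)/C_0(G)$ can be arbitrarily large".

Further separations were found by Briët, Buhrman and Gijswijt [14] and by Briët, Buhrman, Laurent, Piovesan and Scarpa [15]. The best lower bound on the ratio in these works is about $1.23$, and I know of no larger one. The companion question in [13], on the Lovász number, is addressed in the recent preprint [16].

Let $\mathrm{sp}(2k,\mathbb F_2)$ be the *symplectic graph*. Its vertices are the nonzero vectors of $\mathbb F_2^{2k}$. Distinct vertices $w,w'$ are adjacent when $[w,w']=0$, where $[\cdot,\cdot]$ is a nondegenerate alternating form.

**Theorem 2.** *Let $\ell\ge1$ and $k\ge4\ell^2+2\ell$. With shared entanglement, one use of a channel with confusability graph $G_k=\mathrm{sp}(2k,\mathbb F_2)$ transmits $\ell$ bits with zero error. Consequently, for every $k\ge1$,*

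$$C_0^E(G_k)\ge\tfrac12\sqrt k-\tfrac54,\qquad\text{whereas}\qquad C_0(G_k)=\log(2k+1).$$

*In particular, $C_0^E(G_k)=\Omega\big(2^{C_0(G_k)/2}\big)$, and the ratio $C_0^E/C_0$ is unbounded.*

The value of $C_0(G_k)$ is due to Peeters [18]. The new statement is the lower bound on $C_0^E$.

### 1.3 The idea

Liu, Zhang and Wong [1] encode a symbol vector as a Toeplitz matrix $\mathcal T(s)$. Their analysis rests on two facts.

1. Code and channel can be exchanged: $\mathcal T(s)h=\mathcal T(h)s$.
2. A nonzero leading entry gives an invertible triangular Toeplitz block. Hence every nonzero difference of codewords has full rank, and the channel can be undone by a *linear* (zero-forcing) receiver.

Analogues of these facts hold for $2\times2$ triangular Toeplitz matrices over $\mathbb F_{2^\ell}$. Fix an invertible received word $d$, and map each invertible channel $t$ to the zero-forcing solution $t^{-1}d$. By the first analogue, this map is an involution. By the second, it is linear in $d$, so it splits into two parts when $d$ is the difference of two codewords.

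We use one such involution for each binary digit of a label $a\in\mathbb F_{2^\ell}$. For any two distinct labels, the involutions at the digits where they differ together produce the sign $-1$. That sign makes the cross terms cancel in Theorem 1 and gives the orthogonality in Theorem 2. In this way $O(\ell^2)$ bits handle $2^\ell$ labels, where the Hurwitz–Radon construction needs on the order of $2^\ell$ bits.

Several ingredients are borrowed. The signed colourings in Section 3 are Yuzvinsky's intercalate matrices [5]. The cancellation in Lemma 5 is of the kind used in Simon's algorithm [19] and for self-dual bent functions [20]. The coding scheme in Section 4 follows [12, 13]. The link between the two problems was suggested by Hrubeš's use of orthogonal representations in [9].

## 2. Toeplitz involutions

Fix $\ell\ge1$, and put $q=2^\ell$ and $F=\mathbb F_q$. Choose a basis $e_1,\dots,e_\ell$ of $F$ over $\mathbb F_2$, and write $a=\sum_i a_ie_i$ with $a_i\in\mathbb F_2$. Choose an $\mathbb F_2$-linear map $\lambda:F\to\mathbb F_2$ with $\lambda(1)=1$.

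Let $R$ be the commutative ring of lower triangular Toeplitz matrices

$$u+v\varepsilon=\begin{pmatrix}u&0\\ v&u\end{pmatrix},\qquad u,v\in F,\quad\varepsilon^2=0.$$

It has characteristic 2 and $q^2$ elements. Its unit group $R^\times$ consists of the $q^2-q$ elements with $u\ne0$.

Define $\tau:R^\times\to\mathbb F_2$ by $\tau(u+v\varepsilon)=\lambda(v/u)$. Since $(u+v\varepsilon)(u'+v'\varepsilon)=uu'+(uv'+vu')\varepsilon$, we have

$$\tau(tt')=\tau(t)+\tau(t')\qquad(t,t'\in R^\times).\tag{1}$$

For $a\in F$ and $1\le i\le\ell$, define

$$h_{i,a}(t)=a_it+(a+a_ie_i\varepsilon)\,t^{-1}\qquad(t\in R^\times).\tag{2}$$

On non-units, set $\tau(t)=0$ and $h_{i,a}(t)=0$.

**Lemma 3.** *Let $a\ne b$ be elements of $F$, and let $D=\{i:a_i\ne b_i\}$. For $i\in D$ put*

$$d_i=a+b+e_i\varepsilon,\qquad \pi_i(t)=d_it^{-1}\quad(t\in R^\times).$$

*Then, for all $i\in D$ and $t\in R^\times$:*

*(a) $\pi_i$ maps $R^\times$ to itself, and $\pi_i(\pi_i(t))=t$;*

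*(b) $h_{i,a}(t)+h_{i,b}(t)=t+\pi_i(t)$;*

*(c) $\tau(t)+\tau(\pi_i(t))=\tau(d_i)$.*

*Moreover,*

*(d) $\sum_{i\in D}\tau(d_i)=1$.*

*Proof.* Since $a+b\ne0$, the matrix $d_i$ is a unit. The relation $t'=\pi_i(t)$ says $tt'=d_i$, which is symmetric in $t$ and $t'$. This proves (a), and with (1) it proves (c). Part (b) follows from (2) and $a_i+b_i=1$. Finally, $\sum_{i\in D}e_i=a+b$, so

$$\sum_{i\in D}\tau(d_i)=\sum_{i\in D}\lambda\Big(\frac{e_i}{a+b}\Big)=\lambda(1)=1.\qquad\blacksquare$$

Whenever two distinct labels $a,b$ are under discussion, $D$, $d_i$ and $\pi_i$ have these meanings. They are unchanged when $a$ and $b$ are swapped.

## 3. Proof of Theorem 1

We give each cell of an $n_\ell\times n_\ell$ array a colour and a sign. Each colour will yield one bilinear form. A colour is an $\ell$-tuple of local colours, which we define first.

### 3.1 Local colours

A *local row* is a pair $(\alpha,\eta)\in R^2$. A *local column* is a triple $m=(m_0,m_1,c)$ in the additive group $M=R\times R\times\mathbb F_2$. Define $S_0,S_1:R\to M$ by

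$$S_0(\alpha)=(\alpha,0,0),\qquad S_1(\alpha)=(0,\alpha,1).$$

Given an index $i$, a label $a\in F$, a local row $(\alpha,\eta)$ and a local column $m$, put

$$t=\begin{cases}\eta+m_1+c\alpha&\text{if }a_i=0,\\ \eta+m_0+c\alpha&\text{if }a_i=1,\end{cases}
\qquad\quad
g=\begin{cases}0&\text{if }t\in R^\times,\\ a_i&\text{if }t\notin R^\times.\end{cases}\tag{3}$$

The *local colour* is

$$C_{i,a}(\alpha,\eta;m)=\big(\,t,\ \ \alpha+h_{i,a}(t),\ \ m+S_{a_i}(\alpha),\ \ g\,\big).\tag{4}$$

The pair $(t,g)$ takes at most $(q^2-q)+2q=q^2+q$ values. So, for each $i$, the total number of local colours over all labels $a$ is at most

$$(q^2+q)\cdot q^2\cdot2q^4=2q^8(1+1/q).\tag{5}$$

**Lemma 4 (exchange of columns).** *Suppose that*

$$C_{i,a}(\alpha,\eta;m)=C_{i,b}(\beta,\xi;m'),\tag{6}$$

*with first component $t$. Then*

$$C_{i,a}(\alpha,\eta;m')=C_{i,b}(\beta,\xi;m).\tag{7}$$

*Let $t'$ be the first component in (7).*

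*(i) If $a_i=b_i$, then $t'=t$.*

*(ii) If $a_i\ne b_i$, then $t\in R^\times$ and $t'=\pi_i(t)$.*

*(iii) If $a=b$, then $(\alpha,\eta,m)=(\beta,\xi,m')$.*

*Proof.* Write $m=(m_0,m_1,c)$ and $m'=(m_0',m_1',c')$. In characteristic 2, equality of the third components in (6) says

$$m+m'=S_{a_i}(\alpha)+S_{b_i}(\beta).\tag{8}$$

This is symmetric in $m$ and $m'$, so the third components in (7) agree. It remains to compare the other three.

*Case $a_i=b_i$.* If both digits are 0, then (8) reads $m+m'=(\alpha+\beta,0,0)$. If both are 1, it reads $m+m'=(0,\alpha+\beta,0)$. In either case, $m$ and $m'$ agree in the two coordinates used in (3). Exchanging them therefore leaves the first, second and fourth components of both local colours unchanged. This proves (7) and (i).

*Case $a_i\ne b_i$.* By symmetry, assume $a_i=0$ and $b_i=1$. Equality of the fourth components in (6) forces $t\in R^\times$. Equality of the second components, together with Lemma 3(b), gives

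$$\alpha+\beta=t+\pi_i(t).\tag{9}$$

Equation (8) reads $m+m'=(\alpha,\beta,1)$. Hence the first components of the two sides of (7) are

$$\eta+m_1'+c'\alpha=(\eta+m_1+c\alpha)+\beta+\alpha=t+\alpha+\beta,$$

$$\xi+m_0+c\beta=(\xi+m_0'+c'\beta)+\alpha+\beta=t+\alpha+\beta.$$

By (9), both equal $\pi_i(t)$. This is a unit, so both fourth components are 0. By Lemma 3(a),(b) and (9), the sum of the second components is

$$\alpha+\beta+h_{i,a}(\pi_i(t))+h_{i,b}(\pi_i(t))=\alpha+\beta+\pi_i(t)+t=0.$$

This proves (7) and (ii).

Finally, suppose $a=b$. The second components in (6) give $\alpha=\beta$. The third then give $m=m'$, and the first give $\eta=\xi$. This proves (iii). $\blacksquare$

### 3.2 The formula

The sets of rows and columns are

$$\mathcal R=F\times(R^2)^\ell,\qquad\mathcal C=M^\ell.$$

Each has $2^\ell q^{4\ell}=n_\ell$ elements. Take a row $\rho=\big(a,(\alpha_i,\eta_i)_{i\le\ell}\big)$ and a column $\kappa=(m^{(i)})_{i\le\ell}$. We call $a$ the label of $\rho$. Define

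$$\operatorname{col}(\rho,\kappa)=\big(C_{i,a}(\alpha_i,\eta_i;m^{(i)})\big)_{i\le\ell},\qquad
\operatorname{sgn}(\rho,\kappa)=(-1)^{\sum_i a_i\tau(t_i)},$$

where $t_i$ is the first component of the $i$-th local colour.

By (5), the number $N$ of colours satisfies

$$N\le2^\ell q^{8\ell}(1+1/q)^\ell=\frac{n_\ell^2}{q}\,(1+1/q)^\ell<\frac{2n_\ell^2}{q}.\tag{10}$$

The last step uses $(1+1/q)^\ell\le\exp(\ell/2^\ell)\le\exp(1/2)<2$.

**Claim.** *Let $(\rho,\kappa)$ and $(\rho',\kappa')$ be distinct cells of the same colour. Then $(\rho,\kappa')$ and $(\rho',\kappa)$ are distinct cells of the same colour, and*

$$\operatorname{sgn}(\rho,\kappa)\operatorname{sgn}(\rho',\kappa')\operatorname{sgn}(\rho,\kappa')\operatorname{sgn}(\rho',\kappa)=-1.\tag{11}$$

*Proof.* Let $a,b$ be the labels of $\rho,\rho'$. If $a=b$, then Lemma 4(iii), applied for every $i$, shows that the two cells coincide. Hence $a\ne b$, and in particular $\rho\ne\rho'$.

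By Lemma 4, the cells $(\rho,\kappa')$ and $(\rho',\kappa)$ have the same colour. Let $t_i$ and $t_i'$ be the first components of the $i$-th local colours before and after the exchange. The exponent of $-1$ on the left of (11) is

$$\sum_{i=1}^\ell(a_i+b_i)\big(\tau(t_i)+\tau(t_i')\big)
=\sum_{i\in D}\big(\tau(t_i)+\tau(\pi_i(t_i))\big)
=\sum_{i\in D}\tau(d_i)=1,$$

by Lemma 4(ii) and Lemma 3(c),(d). $\blacksquare$

For each colour $\gamma$, define the integer bilinear form

$$f_\gamma=\sum_{\operatorname{col}(\rho,\kappa)=\gamma}\operatorname{sgn}(\rho,\kappa)\,x_\rho y_\kappa .$$

Every cell has exactly one colour, so

$$\sum_\gamma f_\gamma^2=\sum_{\rho,\kappa}x_\rho^2y_\kappa^2+\sum\operatorname{sgn}(\rho,\kappa)\operatorname{sgn}(\rho',\kappa')\,x_\rho x_{\rho'}y_\kappa y_{\kappa'}.$$

The last sum runs over ordered pairs of distinct cells of equal colour. By the Claim, exchanging $\kappa$ and $\kappa'$ permutes these pairs and negates each term. That sum therefore equals its own negative in $\mathbb Z[x,y]$, and so it vanishes. Thus

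$$\sum_\gamma f_\gamma^2=\Big(\sum_{\rho\in\mathcal R}x_\rho^2\Big)\Big(\sum_{\kappa\in\mathcal C}y_\kappa^2\Big).$$

With (10), this proves the first assertion of Theorem 1.

### 3.3 General $n$

For $n<n_1=32$, the stated bound follows from the trivial bound $\sigma_{\mathbb Z}(n)\le n^2$.

Otherwise, take the largest $\ell$ with $n_\ell\le n$. Split each set of variables into $\lceil n/n_\ell\rceil\le2n/n_\ell$ blocks of size $n_\ell$, padding with zeros. Apply the formula to every pair consisting of an $x$-block and a $y$-block. This gives

$$\sigma_{\mathbb Z}(n)\le(2n/n_\ell)^2\cdot2^{1-\ell}n_\ell^2=8n^2\,2^{-\ell}.$$

By maximality of $\ell$,

$$\log n<4(\ell+1)^2+(\ell+1)<(2\ell+\tfrac94)^2,$$

so $\ell>\frac12\sqrt{\log n}-\frac98$. Since $8\cdot2^{9/8}<18$, Theorem 1 follows. $\blacksquare$

## 4. Proof of Theorem 2

The messages will be the $2^\ell$ labels $a\in F$. Identify the additive group of $R$ with $\mathbb F_2^{2\ell}$, and write $\alpha\cdot\eta\in\mathbb F_2$ for the standard dot product.

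### 4.1 Measurement vectors

Let $V$ be the space of real functions on $R\times R^\times$, with its standard inner product. For $1\le i\le\ell$, $a\in F$ and $u=(\alpha,\eta)\in R^2$, define $\varphi_{i,a,u}\in V$ by

$$\varphi_{i,a,u}(z,t)=\frac1{|R|}\,(-1)^{\,z\cdot(\alpha+h_{i,a}(t))\,+\,\eta\cdot t\,+\,a_i\tau(t)}.$$

The sum $\sum_{\alpha,\eta}(-1)^{\alpha\cdot(z+z')+\eta\cdot(t+t')}$ equals $|R|^2$ if $(z,t)=(z',t')$, and 0 otherwise. Hence, for all $i$ and $a$,

$$\sum_{u\in R^2}\varphi_{i,a,u}\,\varphi_{i,a,u}^{\mathsf T}=I_V.\tag{12}$$

**Lemma 5.** *Let $a_i\ne b_i$, $u=(\alpha,\eta)$ and $v=(\beta,\xi)$. If $\langle\varphi_{i,a,u},\varphi_{i,b,v}\rangle\ne0$, then*

$$(\alpha+\beta)\cdot(\eta+\xi)=\tau(d_i).$$

*Proof.* Apply Lemma 3(b) and sum over $z$. This gives

$$\langle\varphi_{i,a,u},\varphi_{i,b,v}\rangle=\frac1{|R|}\sum_{\substack{t\in R^\times\\ t+\pi_i(t)=\alpha+\beta}}(-1)^{(\eta+\xi)\cdot t+\tau(t)}.$$

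By Lemma 3(a), the map $\pi_i$ permutes the range of summation. On that range, $\pi_i(t)=t+\alpha+\beta$. By Lemma 3(c), $\tau(\pi_i(t))=\tau(t)+\tau(d_i)$. So replacing $t$ by $\pi_i(t)$ multiplies every term by

$$(-1)^{(\eta+\xi)\cdot(\alpha+\beta)+\tau(d_i)}$$

and leaves the sum unchanged. If the sum is nonzero, this factor must be $+1$. $\blacksquare$

For $\mathbf u=(u_1,\dots,u_\ell)\in(R^2)^\ell$, put $\Phi_{a,\mathbf u}=\bigotimes_{i=1}^\ell\varphi_{i,a,u_i}\in V^{\otimes\ell}$. By (12),

$$\sum_{\mathbf u}\Phi_{a,\mathbf u}\Phi_{a,\mathbf u}^{\mathsf T}=I\qquad\text{for every }a\in F.\tag{13}$$

### 4.2 Channel inputs

For $u=(\alpha,\eta)$, define two nonzero vectors in $\mathbb F_2^{4\ell+2}$:

$$p(u)=(\alpha,\ \eta,\ \alpha\cdot\eta,\ 1),\qquad p'(u)=(\eta,\ \alpha,\ 1,\ \alpha\cdot\eta).$$

For $v=(\beta,\xi)$ they satisfy

$$p(u)\cdot p'(v)=\alpha\cdot\xi+\eta\cdot\beta+\alpha\cdot\eta+\beta\cdot\xi=(\alpha+\beta)\cdot(\eta+\xi).$$

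Give $W=\mathbb F_2^{4\ell+2}\times\mathbb F_2^{4\ell+2}$ the nondegenerate alternating form $[(f,g),(f',g')]=f\cdot g'+g\cdot f'$. Put $L_0(u)=(p(u),0)$ and $L_1(u)=(0,p'(u))$. Then

$$[L_j(u),L_{j'}(v)]=\begin{cases}0&\text{if }j=j',\\(\alpha+\beta)\cdot(\eta+\xi)&\text{if }j\ne j'.\end{cases}\tag{14}$$

The orthogonal sum $W^\ell$ has dimension $2(4\ell^2+2\ell)\le2k$, so it embeds isometrically in $\mathbb F_2^{2k}$. The nonzero vector

$$w(a,\mathbf u)=\big(L_{a_1}(u_1),\dots,L_{a_\ell}(u_\ell)\big)$$

is therefore a vertex of $G_k$.

Suppose that $a\ne b$ and $\langle\Phi_{a,\mathbf u},\Phi_{b,\mathbf v}\rangle\ne0$. Then the inner product in every tensor factor is nonzero. By (14), Lemma 5 and Lemma 3(d),

$$[w(a,\mathbf u),w(b,\mathbf v)]=\sum_{i\in D}\tau(d_i)=1.\tag{15}$$

### 4.3 The code

For each message $a$ and vertex $w$, define the real positive semidefinite matrix

$$E^a_w=\sum_{\mathbf u:\ w(a,\mathbf u)=w}\Phi_{a,\mathbf u}\Phi_{a,\mathbf u}^{\mathsf T}.$$

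By (13), $\sum_wE^a_w=I$, so $(E^a_w)_w$ is a quantum measurement. Equal or adjacent vertices satisfy $[w,w']=0$. Hence (15) gives

$$E^a_wE^b_{w'}=0\qquad\text{if }a\ne b\text{ and }w,w'\text{ are equal or adjacent.}\tag{16}$$

Sender and receiver share a maximally entangled state of local dimension $\Delta=(\dim V)^\ell$. To send $a$, the sender applies the measurement $(E^a_w)_w$ to her half and transmits the outcome $w$. The receiver's half is left in the unnormalised state $(E^a_w)^{\mathsf T}/\Delta=E^a_w/\Delta$.

Let $Q$ be the set of inputs that can produce the output the receiver sees. It is a clique of $G_k$ and contains $w$. By (16), the matrices $\sum_{w'\in Q}E^b_{w'}$, for $b\in F$, have pairwise orthogonal ranges. The receiver's state is supported in the range indexed by $a$. A projective measurement separating these ranges therefore returns $a$ with certainty.

Thus one channel use carries $\ell$ bits. Repeating the scheme gives $C_0^E(G_k)\ge\ell$.

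### 4.4 The two capacities

For $k\ge6$, take the largest $\ell$ with $4\ell^2+2\ell\le k$. Then

$$k<4(\ell+1)^2+2(\ell+1)<(2\ell+\tfrac52)^2,$$

so $C_0^E(G_k)\ge\ell>\frac12\sqrt k-\frac54$. For $k\le5$, this lower bound is negative and holds trivially.

For the unassisted capacity, recall Haemers' bound [17]. Let $A$ be a matrix over any field, indexed by the vertices of a graph $G$. If $A$ has nonzero diagonal entries and vanishes at every pair of distinct non-adjacent vertices, then $C_0(G)\le\log\operatorname{rank}A$.

The matrix $A_{w,w'}=1+[w,w']$ over $\mathbb F_2$ has these properties for $G_k$, and its rank is at most $2k+1$. So $C_0(G_k)\le\log(2k+1)$, which is all that the separation needs. Equality is Peeters' theorem [18], also proved in [13]. This completes the proof of Theorem 2. $\blacksquare$

## 5. What remains open

Theorem 1 does not determine the order of growth of $\sigma_{\mathbb R}(n)$ or $\sigma_{\mathbb Z}(n)$. In particular, it leaves open whether either is $O(n^{2-\delta})$ for some $\delta>0$. Theorem 2 leaves open whether $C_0^E(G_k)$ grows linearly in $k$.

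In both theorems, the square root comes from using $\ell$ involutions, each acting on $O(\ell)$ bits. A version of the construction using $O(\ell)$ bits in total would answer both questions.

## References

1. J. Liu, J.-K. Zhang, K. M. Wong, *Full-diversity codes for MISO systems equipped with linear or ML detectors*, IEEE Trans. Inform. Theory 54 (2008).
2. J. Radon, *Lineare Scharen orthogonaler Matrizen*, Abh. Math. Sem. Univ. Hamburg 1 (1922).
3. A. Hurwitz, *Über die Komposition der quadratischen Formen*, Math. Ann. 88 (1923), 1–25.
4. D. B. Shapiro, *Compositions of Quadratic Forms*, de Gruyter, 2000.
5. S. Yuzvinsky, *Orthogonal pairings of Euclidean spaces*, Michigan Math. J. 28 (1981).
6. Y.-Q. Hu, H.-L. Huang, C. Zhang, *$\mathbb Z_2^n$-graded quasialgebras and the Hurwitz problem on compositions of quadratic forms*, Trans. Amer. Math. Soc. 370 (2018).
7. P. Hrubeš, A. Wigderson, A. Yehudayoff, *Non-commutative circuits and the sum-of-squares problem*, J. Amer. Math. Soc. 24 (2011), 871–898.
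8. P. Hrubeš, A. Wigderson, A. Yehudayoff, *An asymptotic bound on the composition number of integer sums of squares formulas*, Canad. Math. Bull. 56 (2013), 70–79.
9. P. Hrubeš, *A subquadratic upper bound on sum-of-squares composition formulas*, CCC 2024, LIPIcs 300, 12:1–12:11.
10. C. Zhang, H. Zhu, *The Hurwitz sum-of-squares problem depends on the base field*, arXiv:2605.00590.
11. R. Raz, *Exponential lower bounds for non-commutative circuits*, arXiv:2612.06725.
12. T. Cubitt, D. Leung, W. Matthews, A. Winter, *Improving zero-error classical communication with entanglement*, Phys. Rev. Lett. 104 (2010).
13. D. Leung, L. Mančinska, W. Matthews, M. Ozols, A. Roy, *Entanglement can increase asymptotic rates of zero-error classical communication over classical channels*, Comm. Math. Phys. 311 (2012); arXiv:1009.1195.
14. J. Briët, H. Buhrman, D. Gijswijt, *Violating the Shannon capacity of metric graphs with entanglement*, Proc. Natl. Acad. Sci. USA 110 (2013); arXiv:1207.1779.
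15. J. Briët, H. Buhrman, M. Laurent, T. Piovesan, G. Scarpa, *Entanglement-assisted zero-error source-channel coding*, IEEE Trans. Inform. Theory 61 (2015); arXiv:1308.4283.
16. *Entanglement-assisted Shannon capacity can be smaller than the Lovász theta function*, arXiv:2612.15316.
17. W. Haemers, *An upper bound for the Shannon capacity of a graph*, Colloq. Math. Soc. János Bolyai 25 (1978).
18. R. Peeters, *Orthogonal representations over finite fields and the chromatic number of graphs*, Combinatorica 16 (1996).
19. D. Simon, *On the power of quantum computation*, SIAM J. Comput. 26 (1997).
20. C. Carlet, L. E. Danielsen, M. G. Parker, P. Solé, *Self-dual bent functions*, Int. J. Inf. Coding Theory 1 (2010).
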